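\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\yy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
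\DeclareMathOperator{\Amp}{Amp}

\begin{document}
\title{Stability threshold of the plane Poiseuille flow\\ with no-slip boundary conditions in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a threshold theorem for the plane Poiseuille flow in a three-dimensional periodic channel with no-slip walls. If the perturbation is smaller than $\epsilon_0\nu^{3/2}$ in $H^4$, then the solution is global, stays close to the Poiseuille flow, and its $x$-dependent part decays at the enhanced rate $\nu^{1/2}$. The best previous exponent was $7/4$, due to Chen, Ding, Lin and Zhang, who conjectured the value $3/2$ on the basis of Chapman's formal asymptotics. We also show that $3/2$ is the exact threshold for the secondary instability of streaks: for $1<\beta<3/2$, a streamwise vortex of size $\nu^\beta$ creates a flow that amplifies infinitesimal disturbances by more than any power of $\nu^{-1}$. The main difficulty is a time-dependent streak, which is too large to be treated as a forcing term and must be kept in the linearized operator.
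\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper concerns the stability threshold of the plane Poiseuille flow in the channel $\Omega=\mathbb T\times[-1,1]\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The fluid is driven by a constant pressure gradient and sticks to the walls, so its velocity solves
\[
\pa_t\tilde u+\tilde u\cdot\na\tilde u-\nu\Delta\tilde u+\na p=2\nu e_1,\qquad \dv\tilde u=0,\qquad \tilde u|_{y=\pm1}=0 .
\]
Here $p$ is periodic in $(x,z)$ and $\nu$ is the inverse Reynolds number. The Poiseuille flow is the steady solution $Ue_1$ with $U(y)=1-y^2$. The perturbation $u=\tilde u-Ue_1$ satisfies
\begin{equation}\label{NS}
\begin{aligned}
&\pa_tu+U\pa_xu+U'u_2e_1+u\cdot\na u-\nu\Delta u+\na p=0,\\
&\dv u=0,\qquad u|_{y=\pm1}=0,\qquad u(0)=u_{\rm in}.
\end{aligned}
\end{equation}
We write $\bar f$ for the average of $f$ in $x$, and $f_{\neq}=f-\bar f$.

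The threshold problem asks for the smallest $\gamma$ such that $\|u_{\rm in}\|\ll\nu^\gamma$ guarantees stability. Two effects compete. Mixing damps $u_{\neq}$ at the rate $\nu^{1/2}$. On the other hand, the lift-up term $U'u_2e_1$ converts a streamwise vortex $(\bar u_2,\bar u_3)$ of size $\epsilon$ into a \emph{streak} $\bar u_1$ of size $\epsilon/\nu$, and the streak may itself be unstable. From a formal analysis of this scenario, Chapman \cite{Ch} predicted $\gamma=3/2$.

Two earlier results are closest to ours. The first is due to Chen, Ding, Lin and Zhang \cite{CDLZ}, who proved stability for \eqref{NS} when $\|u_{\rm in}\|_{H^4}\ll\nu^{7/4}$. In that range the streak is smaller than $\nu^{3/4}$ and can be estimated as a forcing term. They conjectured that the threshold is $3/2$, and noted that this requires a study of the secondary instability. The second is the theorem of Bedrossian, He, Iyer, Li and Wang \cite{BHILW} on two-dimensional flows near Couette with no-slip walls. There, a mean flow that is too large to be a forcing term is placed in the linear operator and frozen in time. The resolvent is split into a Navier part and a boundary corrector, and the Navier part is estimated with a positive commutator taken from the energy method. We carry this strategy over to three-dimensional streaks of the Poiseuille flow.

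Our main result is the following.

\begin{theorem}\label{T1}
There are constants $\epsilon_0,\nu_0,c,C>0$ with the following property. Let $0<\nu\le\nu_0$, and let $u_{\rm in}\in H^4(\Omega)$ satisfy
\begin{enumerate}
\item Smallness: $\epsilon:=\|u_{\rm in}\|_{H^4}\le\epsilon_0\nu^{3/2}$;
\item Compatibility: $\dv u_{\rm in}=0$ and $u_{\rm in}|_{y=\pm1}=0$.
\end{enumerate}
Then the strong solution of \eqref{NS} is global, it tends to zero in $H^1$ as $t\to\infty$, and
\begin{gather*}
\sup_{t\ge0}\Big(\nu\|\bar u_1\|_{H^1\cap L^\infty}+\|(\bar u_2,\bar u_3)\|_{H^1\cap L^\infty}+\nu^{1/2}\|u_{\neq}\|_{L^\infty}\Big)\le C\epsilon,\\
\nu^{1/2}\|e^{c\nu^{1/2}t}u_{\neq}\|_{L^\infty_tH^1}+\nu^{1/4}\|e^{c\nu^{1/2}t}u_{\neq}\|_{L^2_tL^2}\le C\epsilon .
\end{gather*}
\end{theorem}

The second result shows that streaks lose their stability exactly at this exponent. If $u_{\rm in}$ does not depend on $x$, then the solution $u=\bar u$ of \eqref{NS} is global. Linearize around it:
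\begin{equation}\label{sec}
\begin{aligned}
&\pa_tv+U\pa_xv+U'v_2e_1+\bar u\cdot\na v+v\cdot\na\bar u-\nu\Delta v+\na p=F,\\
&\dv v=0,\qquad v|_{y=\pm1}=0,\qquad v(0)=0 .
\end{aligned}
\end{equation}
Let $\Amp_\nu(u_{\rm in})$ be the supremum of $\|v\|_{L^2(0,T;L^2)}/\|F\|_{L^2(0,T;H^1)}$ over all $T>0$ and all nonzero $F$ with $\bar F=0$.

\begin{theorem}\label{T2}
{\rm(a)} If $u_{\rm in}$ is independent of $x$ and the assumptions of Theorem \ref{T1} hold, then $\Amp_\nu(u_{\rm in})\le C\nu^{-3/4}$.

{\rm(b)} There is a smooth divergence-free field $\phi=(0,\phi_2,\phi_3)(y,z)$, supported away from the walls, such that for every $\beta\in(1,3/2)$ and every $N$,
\[
\Amp_\nu(\nu^\beta\phi)\ge\nu^{-N}\qquad\text{for all sufficiently small }\nu .
\]
\end{theorem}

\begin{remark}
Theorem \ref{T1} proves the stability half of the conjecture of \cite{CDLZ}, in the same space and with no logarithmic loss. Theorem \ref{T2} proves sharpness in the sense of streak instability, which is the criterion behind Chapman's exponent (see the discussion in \cite{Wa}). It is a linear statement about an exact nonlinear solution, with the disturbance introduced at a time of order $\nu^{-1}$. We do not prove that an unforced solution with data of size $\nu^\beta$ undergoes a nonlinear transition. We also do not recover the inviscid damping estimate that \cite{CDLZ} obtains for smaller data.
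\end{remark}

For the three-dimensional Couette flow, the bound $\gamma\le3/2$ of \cite{BGM} was improved to $\gamma\le1$ in \cite{WZ} without walls, and in \cite{CWZ} with no-slip walls. For the three-dimensional Kolmogorov flow, see \cite{LWZ}. For the two-dimensional Poiseuille flow, see \cite{CZEW,CLSZ,Zh,XC}; the last of these uses a frozen-time argument with Navier boundary conditions.

Several of our tools come from this literature. The splitting into a Navier part and an Airy corrector is due to \cite{CLWZ}, and was applied to the Poiseuille flow in \cite{CDLZ}. Freezing a streak in time is due to \cite{CWZ}. Our unknown $Q$ below is modelled on the good unknown $u_2+(\pa_zV/\pa_yV)u_3$ of \cite{WZ}, which is singular for a non-monotone profile $V$. The use of two different exponential weights also follows \cite{WZ}. In two dimensions, the weighted enstrophy and the dilation commutator that we use appear in \cite{CZEW}, and a bounded function of the dilation generator is used in \cite{Zh}. Unstable streak modes near the centerline were computed in \cite{RSBH} and studied formally in \cite{Ch}. The use of high-order approximate solutions to prove instability goes back to \cite{Gr}.

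\section{Outline}

\subsection{Setup}

We write $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ for the norm and inner product of $L^2(\Omega)$, $\PP$ for the Leray projection, and $\Lambda=(-\pa_x^2-\pa_z^2)^{1/2}$. For a real function $g$ that is independent of $x$, set
\[
B_gu=g\pa_xu+(u\cdot\na g)e_1,\qquad \LL_g=\PP(-\nu\Delta+B_{U+g}),\qquad \|g\|_{\mathcal G}=\|g\|_{H^3}+\|\pa_zg\|_{H^3}.
\]
Most of the work concerns the linearization around the flow $(U+g(t,y,z))e_1$, namely
\begin{equation}\label{lin}
\pa_tu+\LL_{g(t)}u=\PP f,\quad \dv u=0,\quad u|_{y=\pm1}=0,\quad u(0)=u_{\rm in},\qquad \bar u_{\rm in}=\bar f=0 .
\end{equation}
We measure all tangential derivatives of $u$ except $\pa_zu_1$, which is amplified by lift-up. Define
\[
\T u=(\pa_xu,\pa_zu_2,\pa_zu_3),\qquad \|q\|_\sharp=\|\na q\|+\nu^{-1/4}\|q\|,\qquad \|u\|_{\Z}=\|\T u\|_\sharp,
\]
and, on a time interval $[0,T]$,
\[
\|u\|_{X_a}=\|e^{at}\na u\|_{L^\infty L^2}+\|e^{at}u\|_{L^2\Z}.
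\]
The proof has one small parameter $\theta\in(0,1/2)$. We always set
\begin{equation}\label{par}
\kappa=\theta^6,\qquad \delta=\kappa\nu^{1/2},\qquad \ell=\theta\nu^{1/4},\qquad\text{and assume }\nu^{1/4}\le\kappa .
\end{equation}
Implicit constants never depend on $\nu$, $g$, $T$ or on frequencies. They do not depend on $\theta$ until it is fixed in Section \ref{s:st}.

\begin{proposition}\label{P:lin}
There are $\theta,\kappa_1,\nu_0>0$ such that the following holds for $\nu\le\nu_0$. Suppose that $g$ vanishes at $y=\pm1$ and at $t=0$, and that on $[0,T]$
\begin{equation}\label{ghyp}
\|g(t)\|_{\mathcal G}\le\delta,\qquad \|\na\pa_tg\|+\|\na\pa_z\pa_tg\|\le\kappa_1\nu^{3/2}.
\end{equation}
Then for $0\le a\le\delta/2$ the solution of \eqref{lin} satisfies
\[
\|u\|_{X_a}\les\nu^{-1/2}\|u_{\rm in}\|_{H^2}+\nu^{-1}\|e^{at}\T f\|_{L^2L^2}.
\]
\end{proposition}

Write $V=U+g$ and
\[
\psi=u_2,\qquad\omega=\Delta u_2,\qquad\eta=\eta[u]=\pa_zu_1-\pa_xu_3 .
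\]
There are three obstacles to Proposition \ref{P:lin}.

\medskip\noindent
{\bf Challenge A: the streak.} It couples $\eta$ back into the equation for $\omega$, through the term $2g_z\pa_x\pa_yu_3$, which loses a derivative. This term cancels in the equation for $Q$, where
\begin{equation}\label{good}
W=\na V\cdot u,\qquad Q=\na V\cdot\Delta u,\qquad\vartheta=\Lambda^{-1}(2\pa_x\eta-\pa_zQ).
\end{equation}
No division by $\pa_yV$ is involved. Moreover, because $U''$ is constant, the lift-up term cancels in the equation for $\vartheta$. So $\vartheta$ behaves like a passive scalar.

\medskip\noindent
{\bf Challenge B: the nonlocal term.} We need enhanced dissipation for $Q$ and $\na\psi$. As in \cite{BHILW}, we test the Navier resolvent equation against a bounded multiplier with a positive commutator. The singular integral operator used there, from \cite{BHIW}, is designed for monotone flows. We replace it by a smoothed dilation,
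\begin{equation}\label{J}
\mathfrak J=S\mathcal AS,\qquad\mathcal A=y\pa_y+\tfrac12,\qquad S=(1-\ell^2\Delta)^{-1},
\end{equation}
where $S$ has Dirichlet conditions. The smoothing is needed because $Q$ is close to $U'\omega$ only at frequencies below $\ell^{-1}$.

\medskip\noindent
{\bf Challenge C: the walls.} Measured in the norms above, the error made by the boundary corrector has the same order in $\nu$ as the enhanced dissipation. We close the estimate by showing that the slip velocity of the Navier part carries an extra factor $\theta$.

\subsection{Linear Estimate: Time-independent Streak}\label{s:out}

Let $g$ be independent of time, with $\|g\|_{\mathcal G}\le\delta$ and $g|_{y=\pm1}=0$. The Fourier modes in $x$ decouple. By conjugation it suffices to consider functions of the form $e^{ikx}q(y,z)$ with a fixed $k\ge1$. For these, $\|q\|\le k\|q\|\le\|\Lambda q\|\le\|\na q\|$.

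We call $u$ \emph{admissible} if $\dv u=0$ and $\psi|_{y=\pm1}=0$. In that case
\begin{equation}\label{rep}
u_1=\Lambda^{-2}(ik\pa_y\psi-\pa_z\eta),\qquad u_3=\Lambda^{-2}(\pa_z\pa_y\psi+ik\eta),
\end{equation}
and consequently
\begin{equation}\label{equiv}
\begin{aligned}
\|u\|^2&=\|\Lambda^{-1}\na\psi\|^2+\|\Lambda^{-1}\eta\|^2,&\quad\|\T u\|&\approx\|\na\psi\|+\|k\Lambda^{-1}\eta\|,\\
\|\na u\|^2&=\|\Lambda^{-1}\omega\|^2+\|\Lambda^{-1}\na\eta\|^2,&\quad\|\na\T u\|&\approx\|\omega\|+\|k\Lambda^{-1}\na\eta\|.
\end{aligned}
\end{equation}
Let $\mathcal H$ be the space of admissible fields with $\T u\in L^2$. Its inner product is defined by $(u,u)=\|\na\psi\|^2+\|k\Lambda^{-1}\eta\|^2$. Let $\mathcal V\subset\mathcal H$ consist of the fields that vanish on the walls and have $\na\T u\in L^2$. We study the resolvent of $\LL_g$ in two regimes.

\medskip\noindent
{\bf a) High Frequency Regime.} Here a direct energy estimate suffices.

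\begin{proposition}\label{P:hi}
With the no-slip condition, $\LL_g$ is sectorial on $\mathcal H$ and has compact resolvent. For $u,v\in\mathcal V$,
\begin{equation}\label{form}
|(\LL_gu,v)|\les\nu\|\na\T u\|\|\na\T v\|+k\|\T u\|\|\T v\|.
\end{equation}
There is a universal $C_0$ such that, if $\Re\lambda\ge-1$ and $\max\{\Re\lambda,\nu k^2,|\lambda|/k\}\ge C_0$, then
\begin{equation}\label{hi}
\|\T u\|^2+\nu\|\na\T u\|^2\les|((\lambda+\LL_g)u,u)|.
\end{equation}
If $\nu k^2\ge C_0$, the modulus can be replaced by the real part.
\end{proposition}

\noindent
{\bf b) Low Frequency Regime.} Now suppose that
\begin{equation}\label{low}
\nu k^2\le C_0,\qquad|\lambda|\le C_0k,\qquad\Re\lambda\ge-\delta .
\end{equation}
Set $\rho=|\lambda|/k+(\nu/k)^{1/3}$, so that $\nu^{1/2}\les\rho\les1$. The slip on the walls is measured by $[\psi]$, where
\[
[q]=\|\Lambda^{1/2}\pa_yq\|_{L^2(\pa\Omega)}+\rho^{-1/2}\|\pa_yq\|_{L^2(\pa\Omega)}.
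\]
The norm of $H^{-1}$ is dual to $\|\na\cdot\|$ on $H^1_0$. We also use the dual norm
\[
\|q\|_*=\nu^{-1}\sup_{\varphi\in H^1_0}\frac{|\lan q,\varphi\ran|}{\|\varphi\|_\sharp}\le\min\big\{\nu^{-3/4}\|q\|,\ \nu^{-1}\|q\|_{H^{-1}}\big\}.
\]
An admissible force is measured by
\[
\F[f]=\|\Delta f_2\|_*+\nu^{-3/4}\|\T f\|+\nu^{-1/2}\|\na f\|.
\]
In the next two propositions $g$ is smooth, \eqref{low} holds, and $\LL_g$ denotes the differential expression, with no boundary condition imposed.

\begin{proposition}[Navier part]\label{P:Na}
Let $\theta$ be sufficiently small. Let $u$ be smooth and admissible, with $\omega=\eta=0$ on the walls, and let $f=(\lambda+\LL_g)u$. Then
\[
\|u\|_{\Z}\les\F[f],\qquad[\psi]\les\theta\nu^{1/4}\F[f].
\]
\end{proposition}

\begin{proposition}[Boundary corrector]\label{P:B}
For any smooth function $b$ on the walls, there is a smooth admissible field $u^B$ with $\eta^B\equiv0$ and $\omega^B|_{\pa\Omega}=b$, such that
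\[
\|u^B\|_{\Z}+\F[(\lambda+\LL_g)u^B]\les\nu^{-1/4}[\psi^B].
\]
\end{proposition}

These three propositions give the space-time estimate for a fixed streak.

\begin{proposition}\label{P:st}
For a suitable fixed $\theta$ and small $\nu$, the solution of \eqref{lin} satisfies
\begin{align}
\|e^{\delta t}u\|_{L^2\Z}&\les\nu^{-1}\|e^{\delta t}\T f\|_{L^2L^2}&&\text{if }u_{\rm in}=0,\label{stI}\\
\|e^{\delta t}u\|_{L^2\Z}&\les\nu^{-1/2}\|u_{\rm in}\|_{H^2}&&\text{if }f=0\text{ and }g=0.\label{stH}
\end{align}
\end{proposition}

\subsection{Linear Estimate: Time-dependent Streaks}

By \eqref{stI}, the solution forgets its past after a time of order $\nu^{-1/2}$. By \eqref{ghyp}, the streak changes by $\kappa_1\nu$ during that time. This exactly compensates for the factor $\nu^{-1}$ in \eqref{stI}. In Section \ref{s:fr} we turn this observation into a continuous version of the frozen-time scheme, and prove Proposition \ref{P:lin}.

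\subsection{Nonlinear Stability and Streak Instability}

In Section \ref{s:NL} we take for $g$ the part of $\bar u_1$ that is generated by lift-up. The rest of the solution has size $E\approx\nu^{-1/2}\epsilon$, and the bootstrap closes when $E\ll\nu$.

In Section \ref{s:inst} we consider a streak of size $d\gg\nu^{1/2}$. It has an inviscid instability with growth rate of order $d$, located in the layer $|y|\les d^{1/2}$. Viscosity acts on that layer at the rate $\nu/d\ll d$, so it can be corrected for to any order.

\section{The Linearized Problem}

\subsection{Linear Estimates of the Navier Part}\label{s:Na}

Let $\D=\lambda+ikV-\nu\Delta$. Subscripts on $g$ and $V$ denote derivatives, and repeated indices are summed over $\{2,3\}$. The assumptions on $g$ give
\begin{equation}\label{g}
\|g\|_{W^{2,\infty}}\les\delta,\quad|g|+|g_z|\les\delta U,\quad\|q\na^3g\|\les\delta\|\na q\|,\quad\|[\Lambda,g]q\|\les\delta\|q\|.
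\end{equation}
The first bound uses $H^1_yH^1_z\subset L^\infty$, and the second follows from it. The third uses $\na^3g\in L^2_yL^\infty_z$ and $q\in L^\infty_yL^2_z$. For the fourth, the symbol of $\Lambda$ is $1$-Lipschitz, so the commutator is bounded by $\sup_y\sum_m|m||\hat g_m(y)|\les\delta$.

\begin{lemma}\label{L:id}
Let $u$ be smooth and admissible, and let $f=(\lambda+\LL_g)u$. Then
\begin{align}
\D\omega+2ik\psi&=R_\omega+\Delta f_2,\label{eo}\\
\D\eta+\pa_zW&=-ikg_zu_1+\eta[f],\label{ee}\\
\D Q+2ikW&=4\nu\pa_y\omega+R_Q,\label{eQ}\\
\Lambda\D\vartheta&=2k^2g_zu_1+2ik\eta[f]+ikg_zQ+ik[\Lambda,g]\vartheta-\pa_z(4\nu\pa_y\omega+R_Q),\label{et}\\
\Delta W&=Q-4\pa_y\psi+R_W.\label{eW}
\end{align}
The remainders are
\begin{align*}
R_\omega&=ik\big[2g_z(\pa_yu_3-\pa_z\psi)+(g_{yy}-g_{zz})\psi+2g_{yz}u_3\big],\\
R_Q&=ik\,\mathsf b\cdot u-\nu\big[2\dv(\Delta u_j\na g_j)-\Delta u_j\,\Delta g_j\big]+\na V\cdot\Delta f,\\
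R_W&=2\dv(u_j\na g_j)-u_j\Delta g_j,
\end{align*}
where $\mathsf b=2(\na^2V)\na V+(2-\Delta V)\na V$ satisfies $|\mathsf b|\les\delta$.
\end{lemma}

\begin{proof}
We have $\D u+We_1+\na p=f$ for some $p$. Applying $\eta[\cdot]$ gives \eqref{ee}. Taking the divergence gives $\Delta p=-2ikW$. Hence, for $j=2,3$,
\[
\D\Delta u_j=ik\big[2V_n(\pa_ju_n-\pa_nu_j)+2V_{nj}u_n-u_j\Delta V\big]+\Delta f_j .
\]
The case $j=2$ is \eqref{eo}. Now multiply by $V_j$ and sum in $j$. The first term in the bracket vanishes by antisymmetry. Since
\[
\D Q=V_j\D\Delta u_j-\nu(2\na V_j\cdot\na\Delta u_j+\Delta V_j\,\Delta u_j)
\]
and $U''=-2$, we obtain \eqref{eQ}. The vector $\mathsf b$ vanishes when $g=0$, so $|\mathsf b|\les\delta$. Next, multiply \eqref{ee} by $2ik$ and subtract the $z$-derivative of \eqref{eQ}. The terms with $W$ cancel, and \eqref{et} follows. Finally, \eqref{eW} is the Leibniz rule.
\end{proof}

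In the rest of this subsection and in the next one, $u$ and $f$ are as in Proposition \ref{P:Na}. Since $g_z$ vanishes on the walls, so do $W$, $Q$ and $\vartheta$. Set
\[
\F=\F[f],\qquad M=\|u\|_{\Z}+\|Q\|_\sharp+\F .
\]
In particular $k\|\na u\|+\|\omega\|\les M$ and $k\|u\|+\|\na\psi\|+\|Q\|+\|\vartheta\|\les\nu^{1/4}M$.

\begin{lemma}\label{L:Na}
If $\theta$ is sufficiently small, then $M\les\F$, and
\begin{equation}\label{ED}
\|Q\|+\|\na\psi\|\les\ell M .
\end{equation}
\end{lemma}

\begin{proof}
{\bf The remainders.} By \eqref{g},
\begin{equation}\label{R1}
\|R_\omega\|+k\|R_W\|\les\delta M,\qquad\|R_\omega\|_{H^{-1}}+k\|R_W\|_{H^{-1}}\les\delta\nu^{1/4}M .
\end{equation}
To bound $R_Q$, test the velocity equation with $-\Delta u$. This field is admissible, so the pressure drops out. By \eqref{equiv} and the boundary conditions, $\lan u,-\Delta u\ran=\|\na u\|^2$. The field $B_Vu$ vanishes on the walls, and $|\Re\lan\na B_Vu,\na u\ran|\les\|\na u\|^2$. Therefore
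\[
\nu\|\Delta u\|^2\les\|\na u\|^2+\nu^{-1}\|f\|^2\les M^2 .
\]
Using \eqref{g} again, we get
\begin{equation}\label{R2}
\|R_Q\|_*\les\nu^{-3/4}\delta k\|u\|+\delta\|\Delta u\|+\|\Delta f_2\|_*+\nu^{-1}\delta\|\na f\|\les\kappa M+\F .
\end{equation}

\noindent{\bf The energy estimates.} Let $I=\Re\lan ikU'\psi,\pa_y\psi\ran$. We have $W=U'\psi+\na g\cdot u$, and so $\|\na W\|\les\nu^{1/4}M$. Since $\Re\lan ikW,\Delta W\ran=0$, it follows from \eqref{eW} and \eqref{R1} that
\[
\Re\lan2ikW,Q\ran=\Re\lan2ikW,4\pa_y\psi-R_W\ran=8I+O(\kappa\nu M^2).
\]
Test \eqref{eQ} with $Q$ and \eqref{eo} with $-\psi$, and take real parts. Up to errors of size $O(\kappa\nu M^2+\nu\F M)$, this gives
\begin{align*}
\Re\lambda\,\|Q\|^2+\nu\|\na Q\|^2+8I&=-4\nu\Re\lan\omega,\pa_yQ\ran,\\
\Re\lambda\,\|\na\psi\|^2+\nu\|\omega\|^2-I&=0 .
\end{align*}
Add eight times the second identity to the first. Since $4\|\omega\|\|\na Q\|\le\frac34\|\na Q\|^2+\frac{16}3\|\omega\|^2$, we obtain
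\begin{equation}\label{E1}
\nu^{-1}(\Re\lambda)_+\big(\|Q\|^2+\|\na\psi\|^2\big)+\|\na Q\|^2+\|\omega\|^2\les\kappa M^2+\F M .
\end{equation}
Next test \eqref{eo} with $\omega$. The nonlocal term has zero real part, and the right side is bounded by $C\delta M^2+\nu\F\|\omega\|_\sharp$. Young's inequality and $\nu^{3/4}\le\delta$ give
\begin{equation}\label{E2}
|\Re\lambda|\|\omega\|^2+\nu\|\na\omega\|^2\les\delta M^2 .
\end{equation}

\noindent{\bf The positive commutator.} We now prove \eqref{ED}. If $\Re\lambda\ge\theta^{-2}\nu^{1/2}$, it follows from \eqref{E1}. We may therefore assume the opposite inequality. Then \eqref{E2} and \eqref{par} give
\begin{equation}\label{E3}
|\Re\lambda|\|\omega\|+\nu\ell^{-1}\|\na\omega\|\les\ell^2M .
\end{equation}
Since $Q=-2y\omega+\na g\cdot\Delta u$, the first identity in \eqref{S3} gives
\[
2yS\omega+SQ=S\big(\na g\cdot\Delta u-4\ell^2\pa_yS\omega\big).
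\]
The expression in parentheses is bounded in $H^{-1}$ by $C\delta\|\na u\|+C\ell^2\|\omega\|\les\ell^2M$. By \eqref{S1},
\[
\|2yS\omega+SQ\|+\ell\|\na(2yS\omega+SQ)\|\les\ell M .
\]
Using \eqref{S2} and $\mathcal Aq=\pa_y(yq)-q/2$, we deduce
\begin{equation}\label{E4}
\|Q\|\les\|yS\omega\|+\ell M,\qquad\|\mathcal AS\omega\|\les M .
\end{equation}
Put $\lambda_r=-\Im\lambda/k$. Then \eqref{eo} reads
\[
ik\big[(U-\lambda_r)\omega+2\psi\big]=R_\omega+\Delta f_2-(\Re\lambda+ikg)\omega+\nu\Delta\omega .
\]
Apply $S$ and divide by $k$. By \eqref{R1}, \eqref{E3}, \eqref{S1} and $\nu\ell^{-1}\le\ell^2$, the resulting right side has norm $O(\ell^2M)$. The second identity in \eqref{S3} and \eqref{E4} then give
\[
\|(U-\lambda_r)S\omega+2S\psi\|\les\ell^2M .
\]
Pair this function with $\mathcal AS\omega$, which amounts to testing \eqref{eo} with $\mathfrak J\omega$. Lemma \ref{L:pos}, applied to $S\psi$, yields
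\[
\|yS\omega\|^2+\|\na S\psi\|^2\les\ell^2M^2 .
\]
Together with \eqref{E4} and $\|\na(\psi-S\psi)\|\le\ell\|\omega\|$, this proves \eqref{ED}.

\medskip\noindent{\bf Conclusion.} The operators $k\Lambda^{-1}$ and $\pa_z\Lambda^{-1}$ are contractions in all the norms used here. Hence \eqref{et}, \eqref{g} and \eqref{R2} give $\|\D\vartheta\|_*\les\|\omega\|+\kappa M+\F$. By Lemma \ref{L:ps}, the same bound holds for $\|\vartheta\|_\sharp$. Now \eqref{equiv}, \eqref{good}, \eqref{E1} and \eqref{ED} imply
\[
M\les\|\na Q\|+\|\omega\|+\nu^{-1/4}\big(\|Q\|+\|\na\psi\|\big)+\|\vartheta\|_\sharp+\F\les\theta M+(\F M)^{1/2}+\F .
\]
For small $\theta$ this gives $M\les\F$.
\end{proof}

\subsection{Estimate of the Slip Velocity}

\begin{proof}[Proof of Proposition \ref{P:Na}]
By Lemma \ref{L:Na}, it remains to show that $[\psi]\les\ell M$. On the walls, \eqref{rep} gives
\[
\pa_yW=(U'+g_y)\pa_y\psi+g_{yz}\Lambda^{-2}\pa_z\pa_y\psi,\qquad|U'|=2 .
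\]
The traces of $g_y$ and $g_{yz}$ are $O(\delta)$ in $H^{3/2}(\mathbb T)$. They are therefore multipliers of norm $O(\delta)$ on $L^2(\mathbb T)$ and on $\Lambda^{-1/2}L^2(\mathbb T)$. Hence $[\psi]\les[W]$. Also $\|\Delta W\|\les\ell M$, by \eqref{eW}, \eqref{ED} and \eqref{R1}. In view of the trace inequality \eqref{H3}, it suffices to prove
\begin{equation}\label{WU}
\|W/U\|\les\rho\ell M .
\end{equation}

We use a stream function that agrees with $\psi$ at the center and is proportional to $W$ at the walls. Set
\[
\tilde\psi=U\psi-\tfrac y2W=\psi-\tfrac y2\na g\cdot u,\qquad\tilde\omega=U\omega-\tfrac y2Q=\omega-\tfrac y2\na g\cdot\Delta u,\qquad\varphi=\frac{\tilde\psi}{U+\rho}.
\]
From $\rho\ge(\nu/k)^{1/3}\gtrsim\nu^{1/2}$ and \eqref{par} we have
\begin{equation}\label{num}
\delta\les\rho,\qquad\delta\nu^{1/4}+\frac\nu k\big(\rho^{-1}+\nu^{-1/4}\big)\les\rho\ell .
\end{equation}
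Rewrite \eqref{eo} and \eqref{eQ} as
\begin{align*}
ik[(U+\rho)\omega+2\psi]&=(ik\rho-\lambda-ikg)\omega+R_\omega+(\Delta f_2+\nu\Delta\omega),\\
ik[(U+\rho)Q+2W]&=(ik\rho-\lambda-ikg)Q+(R_Q+4\nu\pa_y\omega+\nu\Delta Q).
\end{align*}
In the first line, the three terms on the right are bounded in $H^{-1}$ by constant multiples of $k\rho\ell M$, $\delta\nu^{1/4}M$ and $\nu^{3/4}M$. This follows from \eqref{ED}, \eqref{R1} and \eqref{E2}. In the second line, the first term is $O(k\rho\ell M)$ in $L^2$, and the second is $O(M)$ in $\|\cdot\|_*$.

Test the first line with $U\varphi$ and the second with $-y\varphi/2$, and add. By \eqref{H1} and \eqref{num},
\[
|\lan\tilde\omega,\tilde\psi\ran+2\lan\tilde\psi,\varphi\ran|\les\rho\ell M\|\na\tilde\psi\|.
\]
The difference $\tilde\omega-\Delta\tilde\psi$ has the same form as $R_W$, with $yg_j/2$ in place of $g_j$. Its $H^{-1}$ norm is thus at most $C\delta\|u\|\les\rho\ell M$. So we may replace $\tilde\omega$ by $\Delta\tilde\psi$, and \eqref{H2} gives $\|\na\tilde\psi\|\les\rho\ell M$. Finally $W=-2y\tilde\psi+U\na g\cdot u$, and Hardy's inequality gives \eqref{WU}.
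\end{proof}

\subsection{Boundary Corrector}

Let $A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty Ai(t)\,dt$. We use the following published fact.

\begin{lemma}[{\cite[Lemmas 8.1 and 8.2]{CLWZ}}]\label{L:Ai}
There are $\delta_0,c>0$ such that $A_0$ has no zero in the half-plane $\Im\zeta\le\delta_0$, and in that half-plane
\[
\Big|\frac{A_0'(\zeta)}{A_0(\zeta)}\Big|\les1+|\zeta|^{1/2},\qquad\Re\frac{A_0'(\zeta)}{A_0(\zeta)}\le-c(1+|\zeta|^{1/2}).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:B}]
{\bf The profile.} Fix a Fourier mode $e^{ilz}$ and set
\[
\alpha=\sqrt{k^2+l^2},\quad L=(2k/\nu)^{1/3},\quad\zeta=\frac{\lambda+\nu\alpha^2}{i\nu L^2},\quad\mu^{-1}=L(1+|\zeta|)^{1/2}.
\]
Since $\Re\lambda\ge-\delta$, we have $\Im\zeta\le\delta_0$ for small $\nu$, and
\begin{equation}\label{mu}
\mu^{-2}\approx\alpha^2+k\rho/\nu,\qquad\mu\le\nu^{1/3}.
\end{equation}
For $r\ge0$ let $\Phi(r)=A_0(\zeta+Lr)/A_0(\zeta)$ and $w=-\Phi'$. The Airy equation gives
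\begin{equation}\label{Airy}
\nu w''=(\lambda+\nu\alpha^2+2ikr)w .
\end{equation}
Lemma \ref{L:Ai} and the elementary bound $\int_0^R|\zeta+t|^{1/2}dt\gtrsim R|\zeta|^{1/2}$ give, for some $c>0$,
\begin{equation}\label{w}
|\Phi(r)|\le e^{-cr/\mu},\qquad|w(r)|\les\mu^{-1}e^{-cr/\mu},\qquad|w(0)|\approx\mu^{-1}.
\end{equation}
In this mode we define
\[
\omega^B=c_+w(1-y)+c_-w(1+y),\qquad\psi^B=\Delta^{-1}\omega^B,\qquad\eta^B=0,
\]
where $\Delta^{-1}$ has Dirichlet conditions, and we recover $u^B$ from \eqref{rep}. Since $|w(2)|\ll|w(0)|$, there is a unique choice of $c_\pm$ for which $\omega^B$ has the boundary values $b$. These coefficients decay rapidly in $l$, so $u^B$ is smooth.

\medskip\noindent{\bf The coefficients.} Let $K(r)=\sinh(\alpha(2-r))/\sinh(2\alpha)$. Green's formula gives
\[
\pm\pa_y\psi^B(\pm1)=a_1c_\pm+a_2c_\mp,\qquad a_1=\int_0^2w(r)K(r)\,dr,\quad a_2=\int_0^2w(r)K(2-r)\,dr .
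\]
By convexity $K(2-r)\le r/2$, so $|a_2|\les\mu\ll1$. Integration by parts gives $a_1=1+\int_0^2\Phi K'$. Since $K'<0$,
\[
|a_1|\ge1+\int_0^2e^{-cr/\mu}K'\,dr=\frac c\mu\int_0^2e^{-cr/\mu}K\,dr\gtrsim1 .
\]
In the last step we used $K\ge e^{-\alpha r}/2$ on $[0,1]$ and $\alpha\mu\les1$. Hence $|c_+|+|c_-|\les\mathfrak s$, where $\mathfrak s=|\pa_y\psi^B(1)|+|\pa_y\psi^B(-1)|$.

\medskip\noindent{\bf The error.} Let $\omega^E=\sum_\pm c_\pm(1\mp y)^2w(1\mp y)$. For $r=1\mp y$ we have $U=2r-r^2$. Thus \eqref{Airy} gives $\D\omega^B=ikg\omega^B-ik\omega^E$. By \eqref{w}, in each mode,
\[
\|\omega^B\|\les\mu^{-1/2}\mathfrak s,\qquad\|\na\psi^B\|\les\|U\omega^B\|\les\mu^{1/2}\mathfrak s,\qquad\|\omega^E\|+\|\psi^B\|\les\mu\alpha^{-1/2}\mathfrak s .
\]
The bound on $\na\psi^B$ uses Hardy's inequality. The bound on $\psi^B$ follows by duality from
\[
|\lan\psi^B,q\ran|=|\lan\omega^B,\Delta^{-1}q\ran|\les\|U\omega^B\|_{L^1}\|\pa_y\Delta^{-1}q\|_{L^\infty}\les\mu\mathfrak s\,\alpha^{-1/2}\|q\|.
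\]
Now use \eqref{mu}, $k\le\alpha$ and $\rho\les1$, and sum over $l$. We obtain
\begin{equation}\label{Bb}
\nu^{1/4}\|\omega^B\|+\nu^{-1/4}\|\na\psi^B\|+k\|U\omega^B\|+\nu^{-1/2}k\big(\|\omega^E\|+\|\psi^B\|\big)\les[\psi^B].
\end{equation}
By \eqref{equiv}, this contains the bound on $\|u^B\|_{\Z}$.

Let $f=(\lambda+\LL_g)u^B$. Since $\eta^B=0$, we have $\pa_yu_3^B-\pa_z\psi^B=\Lambda^{-2}\pa_z\omega^B$ and $k\|u^B\|\les\|\na\psi^B\|$. From \eqref{eo}, \eqref{ee}, \eqref{g} and \eqref{Bb} we get
\begin{align*}
\|\Delta f_2\|+\|k\Lambda^{-1}\eta[f]\|&\les k\|\omega^E\|+k\|\psi^B\|+\delta k\|U\omega^B\|+\delta\|\na\psi^B\|\les\nu^{1/2}[\psi^B],\\
\|\Lambda^{-1}\na\eta[f]\|&\les\|\na\psi^B\|+\delta\|\omega^B\|\les\nu^{1/4}[\psi^B].
\end{align*}
By \eqref{equiv}, these bounds imply $\F[f]\les\nu^{-1/4}[\psi^B]$.
\end{proof}

\subsection{Space-time Estimates}\label{s:st}

\begin{lemma}\label{L:slip}
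One can fix $\theta$ so that the following holds for small $\nu$. Assume \eqref{low}, and let $g$ be smooth. Then every smooth admissible $u$ with $\eta|_{y=\pm1}=0$ satisfies
\[
\|u\|_{\Z}\les\F[(\lambda+\LL_g)u]+\nu^{-1/4}[\psi].
\]
\end{lemma}

\begin{proof}
Take $b=\omega|_{\pa\Omega}$ in Proposition \ref{P:B}. Then Proposition \ref{P:Na} applies to $u-u^B$. With $f=(\lambda+\LL_g)u$, the two propositions give
\[
\|u\|_{\Z}\les\F[f]+\nu^{-1/4}[\psi^B],\qquad[\psi^B]\le[\psi]+C\theta\nu^{1/4}\F[f]+C\theta[\psi^B].
\]
The constant $C$ is independent of $\theta$. We fix $\theta$ so that $C\theta\le1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:st}]
It suffices to treat one mode $k\ge1$.

\medskip\noindent{\bf The inhomogeneous solution.} We claim that $\lambda+\LL_g$, with the no-slip condition, is invertible for $\Re\lambda\ge-\delta$, and that
\begin{equation}\label{res}
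\|(\lambda+\LL_g)^{-1}f\|_{\Z}\les\nu^{-1}\|\T f\|,\qquad f\in\mathcal H .
\end{equation}
Outside the regime \eqref{low}, this follows from Proposition \ref{P:hi}. Assume \eqref{low}, and suppose first that $g$ and $f$ are smooth. By Stokes regularity, elements of the kernel are smooth. Lemma \ref{L:slip} shows that the kernel is trivial, and invertibility follows from compactness of the resolvent. Let $v=(\lambda+C_0+1+\LL_g)^{-1}f$. By \eqref{hi}, $\|\T v\|+\nu^{1/2}\|\na\T v\|\les\|\T f\|$. Hence $\|v\|_{\Z}+\F[v]\les\nu^{-1}\|\T f\|$. Since
\[
(\lambda+\LL_g)^{-1}f=v+(C_0+1)(\lambda+\LL_g)^{-1}v,
\]
Lemma \ref{L:slip} gives \eqref{res}.

For any field $f$, we have $\eta[\PP f]=\eta[f]$ and $\Delta(\PP f)_2=-\Lambda^2f_2-\pa_y(\pa_xf_1+\pa_zf_3)$. Therefore
\begin{equation}\label{TP}
\|\T\PP f\|\les\|\T f\|.
\end{equation}
In particular $\PP B_h$ has norm $O(k\|h\|_{\mathcal G})$ on $\mathcal H$. So \eqref{res} extends to general $f$ and $g$ by approximation.

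The operator $\LL_g$ is sectorial and has no spectrum with real part at most $\delta$. Its semigroup therefore decays faster than $e^{-\delta t}$. Extend $f$ by zero outside $[0,T]$. Plancherel's theorem on the line $\Re\lambda=-\delta$, together with \eqref{res} and \eqref{TP}, gives \eqref{stI}.

\medskip\noindent{\bf The homogeneous solution.} Let $g=0$, $f=0$ and $H=\|u_{\rm in}\|_{H^2}$. The modes in $z$ now decouple too, and by density we may take $u_{\rm in}$ smooth. If $\nu k^2\ge C_0$, the last statement of Proposition \ref{P:hi} gives \eqref{stH} by an energy estimate in $\mathcal H$. Otherwise, we bound the Laplace transform $\hat u=(\lambda+\LL_0)^{-1}u_{\rm in}$ in $L^2$ on the line $\Re\lambda=-\delta$.

Suppose $|\lambda|\ge C_0k$. The field $v=\hat u-u_{\rm in}/\lambda$ solves $(\lambda+\LL_0)v=-\LL_0u_{\rm in}/\lambda$. By \eqref{form} and \eqref{hi}, $\|\T v\|+\nu^{1/2}\|\na\T v\|\les H/|\lambda|$. Thus $\|\hat u\|_{\Z}\les\nu^{-1/2}H/|\lambda|$, which is sufficient.

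For $|\lambda|\le C_0k$, we compare with the solution $u^0$ of the Navier problem with the same data:
\[
(\pa_t+ikU-\nu\Delta)\omega^0=-2ik\psi^0,\quad(\pa_t+ikU-\nu\Delta)\eta^0=2y\pa_z\psi^0,\quad(\psi^0,\omega^0,\eta^0)|_{y=\pm1}=0 .
\]
As in \eqref{et}, the function $\vartheta^0=2\Lambda^{-1}(ik\eta^0+y\pa_z\omega^0)$ solves
\[
(\pa_t+ikU-\nu\Delta)\vartheta^0=-4\nu\Lambda^{-1}\pa_z\pa_y\omega^0 .
\]
The $L^2$ energy estimates give $\|q\|_{L^\infty L^2}+\nu^{1/2}\|\na q\|_{L^2L^2}\les H$, first for $q=\omega^0$, then for $q=\vartheta^0$, and hence for $q=k\Lambda^{-1}\eta^0$. Let $u^1(\lambda)$ be the Laplace transform of $e^{-\nu^{1/2}t}u^0$. Since $\delta\le\nu^{1/2}/2$, Plancherel's theorem gives
\[
\int m(\lambda)^2\,d\Im\lambda\les\nu^{-1}H^2,\qquad m(\lambda):=\|\omega^1\|_\sharp+\|k\Lambda^{-1}\eta^1\|_\sharp .
\]
Moreover $(\lambda+\LL_0)(\hat u-u^1)=\nu^{1/2}u^1$, and $\|u^1\|_{\Z}+\F[\nu^{1/2}u^1]\les m$.

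It remains to bound the slip of $u^1$. We have
\[
ik[(U+\rho)\omega^1+2\psi^1]=(ik\rho-\lambda-\nu^{1/2})\omega^1+\nu\Delta\omega^1+\omega_{\rm in}.
\]
Test with $\psi^1/(U+\rho)$. By \eqref{H1}, \eqref{H2} and \eqref{num}, $\|\na\psi^1\|\les\rho\nu^{1/4}m+H/k$. Then \eqref{H3} gives $[\psi^1]\les\nu^{1/4}m+H/(k\rho)$. Lemma \ref{L:slip}, applied to $\hat u-u^1$, now yields
\[
\|\hat u\|_{\Z}\les m+\nu^{-1/4}H/(k\rho).
\]
Since $\int(k\rho)^{-2}\,d\Im\lambda\les\nu^{-1/3}$, the bound \eqref{stH} follows.
\end{proof}

\subsection{The Frozen-time Scheme}\label{s:fr}

\begin{proof}[Proof of Proposition \ref{P:lin}]
{\bf The $L^2_t$ estimate.} Suppose first that $u_{\rm in}=0$. For $s>0$ put $s'=\min\{s,T\}$. On $[0,s']$ we write the equation as
\[
\pa_tu+\LL_{g(s')}u=\PP\big(f+B_{g(s')-g(t)}u\big).
\]
By \eqref{Bh} and \eqref{ghyp}, $\|\T B_{g(s')-g(t)}u\|\les\kappa_1\nu^{3/2}(s-t)\|u\|_{\Z}$. Hence \eqref{stI} gives
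\[
\int_0^{s'}e^{-2\delta(s-t)}\|u\|_{\Z}^2\,dt\les\int_0^{s'}e^{-2\delta(s-t)}\Big(\nu^{-2}\|\T f\|^2+\kappa_1^2\nu(s-t)^2\|u\|_{\Z}^2\Big)dt .
\]
Multiply by $\delta e^{2as}$ and integrate over $s>0$. For $n=0,2$ and $0\le a\le\delta/2$,
\[
\delta\int_t^\infty e^{2as-2\delta(s-t)}(s-t)^n\,ds\approx\delta^{-n}e^{2at}.
\]
Fubini's theorem therefore gives
\[
\|e^{at}u\|_{L^2\Z}\les\nu^{-1}\|e^{at}\T f\|_{L^2L^2}+\kappa_1\kappa^{-1}\|e^{at}u\|_{L^2\Z}.
\]
The left side is finite for each mode $k$, so the last term can be absorbed when $\kappa_1$ is small.

For general data let $u^H=e^{-t\LL_0}u_{\rm in}$. Then $u-u^H$ has zero data and force $f-B_gu^H$. Since $g(0)=0$,
\[
\nu^{-1}\|\T B_gu^H\|\les\nu^{1/2}t\|u^H\|_{\Z}\les e^{\delta t/2}\|u^H\|_{\Z}.
\]
Together with \eqref{stH}, this gives the required bound on $\|e^{at}u\|_{L^2\Z}$.

\medskip\noindent{\bf The $L^\infty_t$ estimate.} Test \eqref{lin} with $Au=-\PP\Delta u$, and recall that $\|u\|_{H^2}\les\|Au\|$. We have $\PP B_Uu=B_Uu+\na p$, where $\Delta p=4y\pa_x\psi$ with homogeneous Neumann conditions. Thus $\|\na p\|_{H^1}\les\|\pa_xu\|$. The field $B_Uu$ vanishes on the walls. Integration by parts and the trace inequality give
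\begin{align*}
|\Re\lan\PP B_Uu,\Delta u\ran|&\le C\|\na u\|^2+C\|\pa_xu\|\|\na u\|^{1/2}\|Au\|^{1/2}\\
&\le\tfrac\nu2\|Au\|^2+C\|\na u\|^2+C\nu^{-1/2}\|\pa_xu\|^2 .
\end{align*}
Also $\nu^{-1}\|B_gu\|^2\les\|\na u\|^2$. Hence $\frac d{dt}\|\na u\|^2\les\|u\|_{\Z}^2+\nu^{-1}\|f\|^2$. Multiply by $e^{2at}$ and integrate in time. Since $\|f\|\le\|\T f\|$, this completes the proof.
\end{proof}

\subsection{Estimates in the High Frequency Regime}

\begin{proof}[Proof of Proposition \ref{P:hi}]
By \eqref{equiv}, the Stokes operator acts separately on $\psi$ and $\eta$, and on each Fourier mode. It is thus self-adjoint on $\mathcal H$, with form domain $\mathcal V$ and form
\[
\mathfrak a(u)=\|\omega\|^2+\|k\Lambda^{-1}\na\eta\|^2\approx\|\na\T u\|^2 .
\]
The embedding $\mathcal V\subset\mathcal H$ is compact. By \eqref{TP}, $\PP B_V$ has norm $O(k)$ on $\mathcal H$. This proves the first assertion and \eqref{form}. It also proves \eqref{hi} when $|\lambda|\ge C_0k$, because then $|\lambda(u,u)+\nu\mathfrak a(u)|\gtrsim|\lambda|(u,u)+\nu\mathfrak a(u)$.

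For the other two cases, let $q=k\Lambda^{-1}\eta$. By \eqref{eo} and \eqref{ee},
\[
(\PP B_Vu,u)=-\lan ikV\omega+2ik\psi-R_\omega,\psi\ran+\big\lan ikVq+k\Lambda^{-1}\big(i[g,\Lambda]q+\pa_zW+ikg_zu_1\big),q\big\ran .
\]
The terms $\lan2ik\psi,\psi\ran$ and $\lan ikVq,q\ran$ are imaginary. Also $|\Re\lan ikV\omega,\psi\ran|\les k\|\psi\|\|\na\psi\|$ and $\|R_\omega\|_{H^{-1}}\les k\|u\|$. Hence $|\Re(\PP B_Vu,u)|\les(u,u)$, uniformly in $k$. Since $\mathfrak a(u)\ge k^2(u,u)$, this term is absorbed when $\Re\lambda\ge C_0$ or $\nu k^2\ge C_0$.
\end{proof}

\section{Nonlinear Estimates}\label{s:NL}

We use the tangential norms
\begin{equation}\label{tan}
\|q\|_{0}=\|q\|+\|\pa_xq\|,\qquad\|q\|_{1}=\|q\|_0+\|\pa_zq\|_0,
\end{equation}
and write $\|q\|_{L^p,j}$ for the $L^p(0,T)$ norm of $\|q(t)\|_j$. For a vector field $w$ we write $w'=(w_2,w_3)$.

\begin{proof}[Proof of Theorem \ref{T1}]
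By the classical local theory, the strong solution persists as long as $\|\na u\|$ is bounded. Its tangential derivatives of order at most two lie in $C_tH^1\cap L^2_tH^2$ on compact subintervals of the lifespan. Let $[0,T]$ be such an interval. Define the streak $g$ and the remainder $w$ by
\[
(\pa_t-\nu\Delta)g=2y\bar u_2,\qquad g|_{y=\pm1}=0,\qquad g(0)=0,\qquad w=u-ge_1 .
\]
Then $w'=u'$ and $w_{\neq}=u_{\neq}$, and
\begin{align}
\pa_tw_{\neq}+\LL_gw_{\neq}&=-\PP\big(w\cdot\na w_{\neq}+w_{\neq}\cdot\na\bar w\big)_{\neq},\label{wn}\\
\pa_t\bar w-\nu\PP\Delta\bar w&=-\PP\,\overline{w\cdot\na w}-(\bar w\cdot\na g)e_1.\label{w0}
\end{align}
In \eqref{w0}, the component $\bar w_1$ solves a heat equation and $\bar w'$ solves a two-dimensional Stokes equation. For both, a solution $q$ with force $F$ and Dirichlet conditions satisfies
\begin{equation}\label{heat}
\|\na q\|_{L^\infty L^2}+\nu^{1/2}\|q\|_{L^2H^2}\les\|\na q(0)\|+\nu^{-1/2}\|F\|_{L^2L^2}.
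\end{equation}
Let $E=E_1+E_2+E_3+E_4$, where
\begin{gather*}
E_1=\|\pa_xw_{\neq}\|_{X_{\delta/2}},\qquad E_2=\|\pa_x\pa_zw_{\neq}\|_{X_0},\qquad E_3=\|\na\bar w_1\|_{L^\infty,1},\\
E_4=\sum_{j=0}^2\Big(\nu^{-1/2}\|\na\pa_z^j\bar w'\|_{L^\infty L^2}+\|\pa_z^j\bar w'\|_{L^2H^2}\Big).
\end{gather*}
Since $\|q_{\neq}\|\le\|\pa_xq\|$, and since $\T\bar w$ involves only $\pa_z\bar w'$, we have
\begin{equation}\label{Ew}
\|\na w\|_{L^\infty,1}+\|\na\T w\|_{L^2,1}+\|\na w'\|_{L^2,1}\les E .
\end{equation}
We assume that $E\le c_1\nu$, with $c_1$ a small constant, and improve this bound.

\medskip\noindent{\bf The streak.} Since $\bar u_2$ vanishes on the walls, so does $\Delta g$. Apply \eqref{heat} to $\Delta\pa_z^jg$, and then use the equation for $g$. For $j\le2$ this gives
\begin{equation}\label{gE}
\|\pa_z^jg\|_{L^\infty H^3}\les\nu^{-1/2}E_4,\qquad\|\na\pa_z^j\pa_tg\|_{L^\infty L^2}\les\nu^{1/2}E_4 .
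\end{equation}
For small $c_1$, the hypotheses \eqref{ghyp} hold.

\medskip\noindent{\bf The nonzero modes.} Apply Proposition \ref{P:lin} to the $x$-derivative of \eqref{wn}, with $a=\delta/2$. In the product estimate \eqref{prod2}, put the norm $\|\cdot\|_0$ and the time weight on the factor $w_{\neq}$. By \eqref{Ew},
\[
E_1\les\nu^{-1/2}\epsilon+\nu^{-1}EE_1 .
\]
The $z$-derivative of \eqref{wn} contains the additional force $-B_{g_z}w_{\neq}$. By \eqref{gE} and $g(0)=0$, we have $\|\na g_z(t)\|_1\les\nu^{1/2}tE\les e^{\delta t/2}E$. So \eqref{Bh} gives $\|\T B_{g_z}\pa_xw_{\neq}\|_{L^2L^2}\les EE_1$. Moreover, \eqref{prod2} and \eqref{Ew} give
\begin{equation}\label{N1}
\|\T(w\cdot\na w)\|_{L^2,1}\les E^2 .
\end{equation}
Proposition \ref{P:lin} with $a=0$ now yields $E_2\les\nu^{-1/2}\epsilon+\nu^{-1}E^2$.

\medskip\noindent{\bf The zero mode.} Write $w\cdot\na w=w_1\pa_xw+w_2\pa_yw+w_3\pa_zw$. By \eqref{prod1}, \eqref{Ew} and \eqref{gE},
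\begin{equation}\label{N2}
\|w\cdot\na w\|_{L^2,1}\les E^2,\qquad\|\bar w\cdot\na g\|_{L^2,1}\les\|\na\bar w'\|_{L^2,1}\|\na g\|_{L^\infty,1}\les\nu^{-1/2}E^2 .
\end{equation}
The term $\pa_z^2(w\cdot\na w')$ is controlled by \eqref{N1}. Applying \eqref{heat} to \eqref{w0} and its $z$-derivatives, we obtain $E_3+E_4\les\nu^{-1/2}\epsilon+\nu^{-1}E^2$.

\medskip\noindent{\bf Conclusion.} We have shown that $E\le c_1\nu$ implies
\[
E\le C\nu^{-1/2}\epsilon+C\nu^{-1}E^2 .
\]
The quantity $E$ is continuous in $T$, and it is $O(\nu^{-1/2}\epsilon)$ at $T=0$. Since $\nu^{-1/2}\epsilon\le\epsilon_0\nu$, a continuity argument gives $E\les\nu^{-1/2}\epsilon$ on the whole lifespan, provided $\epsilon_0$ is small. By \eqref{Ew} and \eqref{gE}, $\|\na u\|$ stays bounded, so the solution is global.

The stated estimates follow from the bound on $E$, from \eqref{gE}, and from $\|q\|_{L^\infty}\les\|\na q\|_1$ for $q$ vanishing on the walls. Finally, $g$ and $\bar w$ solve heat and Stokes equations with forces in $L^2(0,\infty;L^2)$. They therefore tend to zero in $H^1$.
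\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Here $\bar u=ge_1+\bar w$, and \eqref{sec} is \eqref{lin} with the force $F-\bar w\cdot\na v-v\cdot\na\bar w$. Proposition \ref{P:lin}, Lemma \ref{L:prod} and \eqref{Ew} give
\[
\|v\|_{X_0}\les\nu^{-1}\|F\|_{L^2H^1}+\nu^{-1}E\|v\|_{X_0}.
\]
Since $E\les\epsilon_0\nu$, the last term can be absorbed. It remains to note that $\|v\|_{L^2L^2}\le\nu^{1/4}\|v\|_{X_0}$.
\end{proof}

\section{Instability Above the Threshold}\label{s:inst}

In this section we prove Theorem \ref{T2}(b). Fix $\beta\in(1,3/2)$ and set
\[
d=\nu^{\beta-1},\qquad\varsigma=d^{1/2}+\nu d^{-2},\qquad\yy=(y^2+d)^{1/2}.
\]
Then $\nu^{1/2}\le d$, and $\varsigma$ is bounded by a constant times a positive power of $\nu$. This is where we use $\beta<3/2$. All disturbances have $x$-frequency one, so $\pa_x=i$. The subscript $h$ denotes the components in the directions $x$ and $z$.

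\subsection{The Reduced Problem and the Streak}

For $\Re\sigma>0$ and an integer $m$, consider on $\mathbb T$ the operator
\[
\mathcal M(\sigma)p=(\mathfrak m\,p')'-\mathfrak m\,p,\qquad\mathfrak m(\sigma,z)=(\sigma+i\cos mz)^{-3/2}.
\]
This is a holomorphic family of Fredholm operators from $H^2$ to $L^2$. It is invertible for large real $\sigma$, since then $\Re\mathfrak m>0$. By the analytic Fredholm theorem, its inverse is meromorphic in $\Re\sigma>0$.

\begin{lemma}\label{L:red}
For $m$ sufficiently large, there are $\sigma_*$ with $\Re\sigma_*>0$ and $f_*\in C^\infty(\mathbb T)$ with the following property. If $p_*(\sigma)=\mathcal M(\sigma)^{-1}(\mathfrak mf_*)'$, then $\pa_zp_*$ has a pole at $\sigma_*$.
\end{lemma}

\begin{proof}
In the variable $Z=mz$, the equation $\mathcal MP=0$ reads $\pa_Z(\mathfrak m\pa_ZP)=m^{-2}\mathfrak mP$. Take the solution with $P=0$ and $\mathfrak m\pa_ZP=1$ at $Z=0$. As $m\to\infty$, its value at $Z=\pi$ converges, locally uniformly in $\sigma$, to
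\[
\int_0^\pi(\sigma+i\cos Z)^{3/2}\,dZ .
\]
This integral is real for $\sigma>0$ and positive for large $\sigma$. As $\sigma\to0^+$ it tends to $\cos(3\pi/4)\int_0^\pi|\cos Z|^{3/2}dZ<0$. So it has a positive zero. By Hurwitz's theorem, for large $m$ there is $\sigma_*$ with $\Re\sigma_*>0$ such that $P=0$ at $Z=\pi$. Since $\mathfrak m$ is even about $Z=0$ and $Z=\pi$, this solution is periodic.

Return to the variable $z$, and put $f_*=\overline{\mathfrak m(\sigma_*)P'}$. Suppose that $\pa_zp_*$ is holomorphic at $\sigma_*$. By its equation, $p_*$ is then holomorphic there too. Multiplying that equation at $\sigma_*$ by $P$ and integrating gives $\int|\mathfrak mP'|^2dz=0$, which is impossible.
\end{proof}

Fix such an $m$. Take $b\in C_c^\infty(-1,1)$ with $b'(0)\ne0$, and set
\[
\phi=\big(0,\ b(y)\cos mz,\ -m^{-1}b'(y)\sin mz\big).
\]
In the slow time $s=\nu t$, the solution with data $\nu^\beta\phi=\nu d\,\phi$ is $\bar u=(d\,\Gamma,\ \nu d\,\Xi)$, where
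\[
\pa_s\Xi+\PP(d\,\Xi\cdot\na\Xi-\Delta\Xi)=0,\qquad\pa_s\Gamma+d\,\Xi\cdot\na\Gamma-\Delta\Gamma=2y\,\Xi_2 .
\]
Here $\Xi=(\Xi_2,\Xi_3)$, the data are $\Xi(0)=(\phi_2,\phi_3)$ and $\Gamma(0)=0$, and the boundary conditions are Dirichlet.

Let $\Gamma^0$ be the solution for $d=0$. It is a function of $(s,y)$ times $\cos mz$. Differentiating the equations at $s=0$ gives
\[
\Gamma^0(s,0,z)=\big(2b'(0)s^2+O(s^3)\big)\cos mz .
\]
We fix a small $s_0>0$ and multiply $b$ by a constant so that $\Gamma^0(s_0,0,z)=\cos mz$. This defines $\phi$.

By two-dimensional parabolic regularity, $\Gamma$ and $\Xi$ are bounded in every $C^n$ on $[s_0/2,s_0]\times\Omega$, uniformly for $0\le d\le1$. An energy estimate gives $\|\Gamma(s_0)-\Gamma^0(s_0)\|\les d$. By interpolation,
\begin{equation}\label{Gam}
\|\Gamma(s_0)-\Gamma^0(s_0)\|_{C^n}\le C_nd^{1/2}\qquad\text{for every }n .
\end{equation}

\subsection{An Approximate Resolvent}

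Choose a closed disc centered at $\sigma_*$ that lies in $\Re\sigma>0$ and contains no other pole of $\mathcal M^{-1}$. Let $\mathcal O$ be a concentric open annulus in this disc, with positive inner radius, and let $\mathcal C\subset\mathcal O$ be a concentric circle. With $\tau=d(t-s_0/\nu)$, we look for
\begin{equation}\label{ans}
v^{\rm ap}(t)=e^{-it}\oint_{\mathcal C}e^{\sigma\tau}\hat v(\sigma)\,d\sigma .
\end{equation}
Multiplication by $\tau$ corresponds to $-\pa_\sigma$, and $s-s_0=\nu\tau/d$. Fix a large integer $J$, and let $\bar u^{(j)}=\pa_s^j\bar u(s_0)/j!$. After Taylor expansion of $\bar u$, the operator in \eqref{sec} becomes
\[
\mathscr L\hat v=(d\sigma-i-\nu\Delta+B_U)\hat v+\sum_{j<J}\Big(-\frac\nu d\,\pa_\sigma\Big)^j\big(\bar u^{(j)}\cdot\na\hat v+\hat v\cdot\na\bar u^{(j)}\big).
\]

We use two classes of $\nu$-dependent functions, holomorphic in $\sigma\in\mathcal O$ and smooth in $(y,z)$. They are defined by the bounds
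\[
\cS^a:\quad|\pa_y^j\pa_z^lq|\le C\yy^{a-j},\qquad\qquad\cW:\quad|(\nu^{1/2}\pa_y)^j\pa_z^lq|\le C(1+\nu^{-1/2}U)^{-n}.
\]
These must hold for all $j,l,n\ge0$, with constants uniform in $\nu$ and locally uniform in $\sigma$. Both classes are stable under $\pa_\sigma$. For $a\ge0$ we have $\cS^{-a}\subset d^{-a/2}\cS^0$. The operator $\int_0^y$ maps $\cS^a$ into $\cS^{a+1}$ for $a\ge0$, and it maps $\cW$ into $\nu^{1/2}\cW$.

\begin{lemma}\label{L:app}
For every vector field $f\in\cS^0+\cW$, there are a divergence-free field $v\in\cS^{-2}+\cW$ vanishing on the walls and a smooth function $p$ such that
\[
\mathscr Lv+\na p-f\in\varsigma(\cS^0+\cW).
\]
If $f=f_*e_3$, then $d\,v_3|_{y=0}=(\sigma+i\cos mz)^{-1}(f_*-\pa_zp_*)+O(\varsigma)$.
\end{lemma}

\begin{proof}
Subtracting $\na\int_0^yf_2$, we may assume that $f_2=0$. Write $f=f^{\cS}+f^{\cW}$, with both terms horizontal. Set
\[
V_0=U+d\cos mz,\qquad D=d\sigma-i+iV_0=d(\sigma+i\cos mz)-iy^2 .
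\]
Since $\Re\sigma$ is bounded below on $\mathcal O$, we have $D^{\pm1}\in\cS^{\pm2}$. We use the classical displacement variable $\xi$. If $v=D\xi-(\xi\cdot\na V_0)e_1$, then
\begin{equation}\label{disp}
\dv v=D\dv\xi,\qquad(d\sigma-i+B_{V_0})v=D^2\xi .
\end{equation}

\noindent{\bf The central layer.} Let $\xi_h^0=D^{-2}(f_h^{\cS}-\na_hp_0)$, and choose $p_0=p_0(\sigma,z)$ so that
\begin{equation}\label{solv}
\dv_h\int_{-1}^1\xi_h^0\,dy=0 .
\end{equation}
Rescaling $y$ shows that, with all derivatives in $z$,
\[
d^{3/2}\int_{-1}^1D^{-2}dy=\tfrac\pi2e^{i\pi/4}\,\mathfrak m+O(d^{3/2}),\qquad d^{3/2}\int_{-1}^1D^{-2}f_h^{\cS}\,dy=O(1).
\]
So \eqref{solv} is a small perturbation of an equation for $\mathcal M(\sigma)$, which is uniformly invertible on $\mathcal O$. It has a unique solution $p_0\in\cS^0$. If $f=f_*e_3$, then $p_0=p_*+O(d^{3/2})$ with all derivatives.

Thus $\xi_h^0\in\cS^{-4}$. Set $\xi_2^0=-\int_{-1}^y\dv_h\xi_h^0$. By \eqref{solv} this function vanishes on both walls. Integrating from the nearer wall shows that $\xi_2^0\in\cS^{-3}$. We now have $D^2\xi^0+\na p_0=f^{\cS}+D^2\xi_2^0e_2$. Modulo a gradient, the last term equals $-f^1$, where
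\[
f^1=\na_h\int_0^yD^2\xi_2^0\in\cS^2 .
\]

\noindent{\bf The outer flow.} Solve the coercive Neumann problem
\[
\xi^1=\yy^{-4}(\na p_1-f^1),\qquad\dv\xi^1=0,\qquad\xi_2^1|_{y=\pm1}=0 .
\]
Its energy estimate is $\|\yy^{-2}\na p_1\|\le\|\yy^{-2}f^1\|\les1$, and the same holds for all derivatives in $z$. Note that $|p_1|\le|\na p_1|$. The Sobolev inequality on $y$-intervals of length comparable to $\yy$ gives $|\pa_z^lp_1|\les\yy^{3/2}$. Hence $|\pa_z^l\xi_h^1|\les\yy^{-5/2}$. Integrating $\pa_y\xi_2^1=-\dv_h\xi_h^1$ from the nearer wall gives $|\pa_z^l\xi_2^1|\les\yy^{-3/2}$. This equation and $\pa_yp_1=\yy^4\xi_2^1$ then control the $y$-derivatives by induction. So $\xi_h^1\in\cS^{-5/2}$ and $\xi_2^1\in\cS^{-3/2}$.

Since $D^2+\yy^4\in d\,\cS^2$, we obtain
\[
D^2\xi^1+\na p_1-f^1\in d\,\cS^{-1/2}\subset d^{3/4}\cS^0 .
\]
Let $v^{\rm int}$ be the velocity associated with $\xi^0+\xi^1$. It is admissible, $v^{\rm int}_h\in\cS^{-2}$ and $v^{\rm int}_2\in\cS^{-1}$. By \eqref{disp}, it solves the inviscid problem for $V_0$ with force $f^{\cS}$, up to a gradient and an error in $d^{3/4}\cS^0$.

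We check the other terms of $\mathscr Lv^{\rm int}$.
\begin{itemize}
\item The viscous term lies in $\nu\cS^{-4}\subset\nu d^{-2}\cS^0$.
\item By \eqref{Gam}, $\Gamma(s_0)-\cos mz\in\cS^1$. So the rest of the streak contributes an element of $d\,\cS^{-1}\subset d^{1/2}\cS^0$.
\item The terms containing $\nu d\,\Xi$ lie in $\nu d\,\cS^{-3}\subset\nu d^{-1/2}\cS^0$.
\item The remaining terms have $j\ge1$, and lie in $(\nu/d)\,d\,\cS^{-2}\subset(\nu/d)\cS^0$.
\end{itemize}
All of these belong to $\varsigma\cS^0$.

\medskip\noindent{\bf The wall layers.} Solve the ordinary differential equation
\[
(-i-\nu\pa_y^2)v_h^{\rm w}=f_h^{\cW},\qquad v_h^{\rm w}=-v_h^{\rm int}\ \text{ at }y=\pm1 .
\]
Its Green function is bounded by $C\nu^{-1/2}e^{-|y-y'|/\sqrt{2\nu}}$, and the boundary data are bounded with all derivatives in $z$. Hence $v_h^{\rm w}\in\cW$. Set $v_2^{\rm w}=-\int_0^y\dv_hv_h^{\rm w}\in\nu^{1/2}\cW$. Since $U\cW\subset\nu^{1/2}\cW$, we get $\mathscr Lv^{\rm w}-f^{\cW}\in d\,\cW$.

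It remains to remove the normal velocities $n_\pm=v_2^{\rm w}|_{y=\pm1}=O(\nu^{1/2})$. Let $\chi_\pm(y)$ be smooth, equal to one near $y=\pm1$, and supported in $\pm y>1/2$. The field
\[
v=v^{\rm int}+v^{\rm w}-\sum_\pm(i\chi_\pm'n_\pm,\ \chi_\pm n_\pm,\ 0)
\]
is divergence-free and vanishes on the walls. The last sum contributes an error in $\nu^{1/2}\cS^0$.

Finally, at $y=0$ the contributions of $\xi^1$ and $v^{\rm w}$ to $d\,v_3$ are $O(d^{3/4})$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Constants may depend on $J$. Apply Lemma \ref{L:app} to $f_*e_3$, and then repeatedly to the error. We obtain a divergence-free field $\hat v\in\cS^{-2}+\cW$, vanishing on the walls, such that
\[
\mathscr L\hat v+\na\hat p-f_*e_3\in\varsigma^J(\cS^0+\cW),\qquad d\,\hat v_3|_{y=0}=\frac{f_*-\pa_zp_*}{\sigma+i\cos mz}+O(\varsigma).
\]
Define $v^{\rm ap}$ by \eqref{ans}. By Lemma \ref{L:red}, the fraction above has a pole at $\sigma_*$. Its contour integral against $e^{\sigma\tau}$ is therefore $e^{\sigma_*\tau}$ times a nonzero polynomial in $\tau$, which does not depend on $\nu$. Also $|\pa_yv_3^{\rm ap}|\les d^{-3/2}$ for $|y|\le1/2$ and $\tau\le0$. Integrating over $|y|\le cd^{1/2}$ with $c$ small, we find
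\begin{equation}\label{lower}
\int_{-1\le\tau\le0}\|v^{\rm ap}\|^2\,dt\gtrsim1 .
\end{equation}

Let $R=J\log(1/\nu)$, and let $\chi$ be smooth with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $v=\chi(\tau+R)v^{\rm ap}$ and $T=s_0/\nu$. For small $\nu$, the field $v$ vanishes for $s\le s_0/2$. It solves \eqref{sec} on $[0,T]$ with a force $F$ that we now estimate.

The term $f_*e_3$ does not depend on $\sigma$, so it does not contribute to the contour integral. On $\mathcal C$ we have $\|\hat v\|_{H^2}\les\nu^{-1}$, and $|e^{\sigma\tau}|\le e^{c_*\tau}$ for $\tau\le0$, where $c_*>0$ is independent of $J$. The iteration error, the Taylor remainder and the cutoff therefore give
\[
\sup_{t\le T}\|F(t)\|_{H^1}\les\nu^{-1}\big(\varsigma^J+(\nu R/d)^J+e^{-c_*R}\big).
\]
Given $N$, choose $J$ so large that $\|F\|_{L^2(0,T;H^1)}\le\nu^{N+1}$ for small $\nu$. Since $v$ and $F$ are proportional to $e^{ix}$, taking real parts does not change the ratio of their norms. By \eqref{lower}, $\Amp_\nu(\nu^\beta\phi)\ge\nu^{-N}$ for small $\nu$.
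\end{proof}

\appendix

\section{Properties of the Multiplier $\mathfrak J$}

Except in Lemma \ref{L:prod}, all functions in the appendices have a fixed $x$-frequency $k\ge1$. Recall \eqref{J}. The spectral theorem for the Dirichlet Laplacian gives
\begin{equation}\label{S1}
\|Sq\|+\ell\|\na Sq\|\les\min\{\|q\|,\ell^{-1}\|q\|_{H^{-1}}\},\qquad\|Sq\|\les\nu\ell^{-1}\|q\|_* .
\end{equation}
The last bound is dual to $\|Sq\|_\sharp\les\ell^{-1}\|q\|$. If $q$ vanishes on the walls, it also gives
\begin{equation}\label{S2}
\|\na Sq\|\le\|\na q\|,\qquad\|q-Sq\|\le\ell\|\na q\|,\qquad\|\na(q-Sq)\|\le\ell\|\Delta q\|.
\end{equation}
Applying $1-\ell^2\Delta$ to both sides verifies the identities
\begin{equation}\label{S3}
ySq=S(yq)-2\ell^2S\pa_ySq,\qquad USq=S(Uq)+4\ell^2\mathfrak Jq .
\end{equation}

\begin{lemma}\label{L:pos}
Let $q$ be smooth with $q=\Delta q=0$ on the walls, and let $\lambda_r\in\mathbb R$. Then
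\[
\Re\lan(U-\lambda_r)\Delta q+2q,\ \mathcal A\Delta q\ran=\|y\Delta q-\pa_yq\|^2+\|\Lambda q\|^2\gtrsim\|y\Delta q\|^2+\|\na q\|^2 .
\]
\end{lemma}

\begin{proof}
Integration by parts gives $\Re\lan(U-\lambda_r)\Delta q,\mathcal A\Delta q\ran=\|y\Delta q\|^2$ and
\[
2\Re\lan q,\mathcal A\Delta q\ran=-2\Re\lan\mathcal Aq,\Delta q\ran=-2\Re\lan\pa_yq,y\Delta q\ran+\|\na q\|^2 .
\]
This proves the identity. Let $h=y\Delta q-\pa_yq$. Two more integrations by parts give
\begin{align*}
-\Re\lan h,yq\ran&=\|y\na q\|^2-\tfrac32\|q\|^2,\\
-\Re\lan h,U\pa_yq\ran&=\tfrac12\int(3-5y^2)|\pa_yq|^2-\tfrac12\int(1-3y^2)|\Lambda q|^2 .
\end{align*}
The first line bounds $\|y\na q\|$ by $C(\|h\|+\|\Lambda q\|)$. The second then bounds $\|\pa_yq\|$ by the same quantity. Since $y\Delta q=h+\pa_yq$, the inequality follows.
\end{proof}

\section{Auxiliary Lemmas}

The first lemma is the standard resolvent bound for a passive scalar.

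\begin{lemma}\label{L:ps}
If $\kappa$ is sufficiently small and $\Re\lambda\ge-\delta$, then $\|q\|_\sharp\les\|\D q\|_*$ for all $q\in H^1_0$.
\end{lemma}

\begin{proof}
Let $h=\nu^{1/4}$. The real part of $\lan\D q,q\ran$ gives
\[
\|\na q\|^2\le\kappa h^{-2}\|q\|^2+\|\D q\|_*\|q\|_\sharp .
\]
Let $\lambda_r=-\Im\lambda/k$ and $y_0=(1-\lambda_r)_+^{1/2}$. Let $\chi(y)$ be the function $(y_0-|y|)/h$, truncated to take values in $[-1,1]$. Then $\|\chi q\|_\sharp\les\|q\|_\sharp$ and $\chi(U-\lambda_r)\ge0$. Moreover, $\chi(U-\lambda_r)\ge h^2$ where $||y|-y_0|\ge h$. The imaginary part of $\lan\D q,\chi q\ran$, divided by $k$, gives
\[
h^2\int_{||y|-y_0|\ge h}|q|^2\les\delta\|q\|^2+\nu h^{-1}\|q\|\|\na q\|+\nu\|\D q\|_*\|q\|_\sharp .
\]
On the complementary set, the integral of $|q|^2$ is at most $Ch\|q\|\|\na q\|$. Since $\nu=h^4$, we obtain $h^{-2}\|q\|^2\les\|\na q\|^2+\|\D q\|_*\|q\|_\sharp$ for small $\kappa$. Combining this with the first inequality proves the lemma.
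\end{proof}

\begin{lemma}
Let $0<\rho\les1$, let $q\in H^2\cap H^1_0$, and put $\varphi=q/(U+\rho)$. Then
\begin{gather}
\|q/U\|+\|\varphi\|+\rho\|\na\varphi\|+\|\na(U\varphi)\|\les\|\na q\|,\label{H1}\\
\|\na q\|^2\les\|\na q\|^2-2\lan q,\varphi\ran,\label{H2}\\
[q]\les\|\Delta q\|+\rho^{-1}\|q/U\|.\label{H3}
\end{gather}
\end{lemma}

\begin{proof}
The bound \eqref{H1} follows from Hardy's inequality and $U\varphi=q-\rho\varphi$.

For \eqref{H2}, let $\mathcal Q=\|\na q\|^2-2\int|q|^2/U$. Since $U''=-2$,
\[
\mathcal Q=\|\pa_yq-U'q/U\|^2+\|\Lambda q\|^2\ge\|q\|^2 .
\]
Hence $\|\na q\|^2\le\mathcal Q+2\|q\|\|q/U\|\le\mathcal Q+C\mathcal Q^{1/2}\|\na q\|$. So $\|\na q\|^2\les\mathcal Q$, which implies \eqref{H2}.

For \eqref{H3}, recall that $\|\na^2q\|=\|\Delta q\|$. The usual trace inequality bounds the first term of $[q]$ by $C\|\Delta q\|$. At a point at distance $r\le1$ from the wall $y=\pm1$, Taylor's formula gives
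\[
|\pa_yq(\pm1)|\le|q|/r+r^{1/2}\|\pa_y^2q\|_{L^2_y}.
\]
Squaring and averaging over $0<r<\min\{\rho,1\}$ bounds the second term.
\end{proof}

\begin{lemma}\label{L:prod}
Recall the norms \eqref{tan}. Let $j\in\{0,1\}$, and let $(n,n')$ be $(1,j)$ or $(j,1)$. If the function $q$ and the vector fields $v,w$ vanish on the walls, then
\begin{align}
\|q\tilde q\|_j&\les\|\na q\|_n\|\tilde q\|_{n'},\label{prod1}\\
\|\T(v\cdot\na w)\|_j&\les\|\na\T v\|_n\|\na w\|_{n'}+\|\na v\|_n\|\na\T w\|_{n'}.\label{prod2}
\end{align}
If $j=0$ and the factor measured in $\|\cdot\|_1$ is independent of $x$, then $\|\cdot\|_0$ may be replaced by $\|\cdot\|$. In particular, if $h(y,z)$ vanishes on the walls and $\bar w=0$, then
\begin{equation}\label{Bh}
\|\T B_hw\|\les\big(\|\na h\|+\|\na\pa_zh\|\big)\|\na\T w\|.
\end{equation}
\end{lemma}

\begin{proof}
The space $H^1_xH^1_z$ is an algebra, and it acts by multiplication on $H^1_xL^2_z$ and on $L^2_{x,z}$. Estimate $q$ in $L^\infty_y$, using the fundamental theorem of calculus, and $\tilde q$ in $L^2_y$. This gives \eqref{prod1}.

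Each component of $\T(v\cdot\na w)$ is a sum of products of the three types $(\T v)(\na w)$, $v\,(\na\T w)$ and $(\na v)(\T w)$. Indeed, the only term that contains $\pa_zv_1$ is $\pa_zv_1\,\pa_xw'$, and it is of the third type. Since $\T v$ and $\T w$ vanish on the walls, \eqref{prod2} follows from \eqref{prod1}.

For \eqref{Bh}, write $B_hw=he_1\cdot\na w+w\cdot\na(he_1)$. Then use $\T(he_1)=0$ and $\|\na w\|\le\|\na\T w\|$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\small

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, \emph{On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017).

\bibitem{BHILW} J. Bedrossian, S. He, S. Iyer, L. Li and F. Wang, \emph{Stability threshold of close-to-Couette shear flows with no-slip boundary conditions in 2D}, arXiv preprint, October 2025.

\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, \emph{Stability threshold of nearly-Couette shear flows with Navier boundary conditions in 2D}, arXiv:2311.00141.

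\bibitem{Ch} S. J. Chapman, \emph{Subcritical transition in channel flows}, J. Fluid Mech. 451 (2002).

\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang, \emph{Nonlinear stability for 3-D plane Poiseuille flow in a finite channel}, arXiv:2310.11694.

\bibitem{CLSZ} Q. Chen, H. Li, S. Shen and Z. Zhang, \emph{Asymptotic stability of the symmetric flow via inviscid damping and enhanced dissipation}, arXiv:2510.18361.

\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, \emph{Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020). Lemma numbers refer to arXiv:1808.08736.

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, \emph{Transition threshold for the 3D Couette flow in a finite channel}, Mem. Amer. Math. Soc. 296 (2024); arXiv:2006.00721.

\bibitem{XC} X. Chen, \emph{Stability thresholds for the two-dimensional plane Poiseuille flow}, arXiv:2612.05218.

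\bibitem{CZEW} M. Coti Zelati, T. M. Elgindi and K. Widmayer, \emph{Enhanced dissipation in the Navier--Stokes equations near the Poiseuille flow}, Comm. Math. Phys. 378 (2020).

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, \emph{Pseudospectral bound and transition threshold for the 3D Kolmogorov flow}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{RSBH} S. C. Reddy, P. J. Schmid, J. S. Baggett and D. S. Henningson, \emph{On stability of streamwise streaks and transition thresholds in plane channel flows}, J. Fluid Mech. 365 (1998).

\bibitem{Wa} F. Waleffe, \emph{On transition scenarios in channel flows}, manuscript, University of Wisconsin.

\bibitem{WZ} D. Wei and Z. Zhang, \emph{Transition threshold for the 3D Couette flow in Sobolev space}, Comm. Pure Appl. Math. 74 (2021).

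\bibitem{Zh} N. Zhang, \emph{Nonlinear stability of two-dimensional Poiseuille flow via a dilation multiplier}, arXiv:2611.28750.

\end{thebibliography}
\end{document}
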